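\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{questions}{Questions}
\newtheorem*{introfour}{Theorem~\ref{thm:fourfolds}}
\newtheorem*{introthree}{Theorem~\ref{thm:threefolds}}
\newtheorem*{introrat}{Theorem~\ref{thm:rational}}
\newtheorem*{introhyp}{Theorem~\ref{thm:hyperbolic}}
\newtheorem*{introall}{Theorem~\ref{thm:all}}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{ntn}{Notation}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
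\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}

\setlist[enumerate,1]{label={\rm(\arabic*)}, ref={\rm\arabic*}}

\title[Odd torsion and simplicial volume of real loci]{Odd torsion, simplicial volume, and complexification for real projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give negative answers to two questions on how the complex locus of a smooth real projective variety controls its real locus. The first concerns the Smith--Thom inequality at an odd prime $p$. In every dimension $n\geq4$, we construct varieties whose complex loci have the same torsion-free cohomology groups, Hodge numbers, and Chern numbers, and whose real loci have unbounded Betti numbers modulo $p$. In dimension $3$, we do the same with the Betti numbers modulo $2$ in place of the integral cohomology. The second concerns the simplicial volume of the real locus. We show that it is bounded in terms of the Chern numbers if and only if $n\leq 2$. For threefolds, no such bound exists even if the real locus is orientable and hyperbolic.
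\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth, geometrically connected, projective variety of dimension $n$ over $\R$. Its real locus $\R X$ is the fixed locus of the complex conjugation of its complex locus $\C X$. Writing $b_*(-;\F)$ for the sum of the Betti numbers over a field $\F$, we have the Smith--Thom inequality
\begin{equation}\label{eq:ST}
b_*(\R X;\F_2)\leq b_*(\C X;\F_2);
\end{equation}
\textit{cf.} \cite{Tho65,DK00}. Likewise, the Chern numbers of $\C X$ determine the Stiefel--Whitney numbers of $\R X$; \textit{cf.} \cite{BH61}. Both statements are specific to the prime $2$.

Other invariants of $\R X$ are usually estimated by means of a projective embedding. Morse theory bounds the Betti numbers over any field in terms of the degree, as in the work of J.~Milnor \cite{Mil64} and R.~Thom \cite{Tho65}. Y.~Laszlo and C.~Viterbo \cite{LV06} bounded the Pontryagin numbers in the same terms. In fact, a given dimension and degree allow only finitely many real loci up to diffeomorphism. When the canonical class or its opposite is ample, T.~Matsusaka's theorem \cite{Mat72} provides a real embedding whose degree is bounded by the Chern numbers. In general there is no such embedding, and one is led to the following questions. To our knowledge, they go back to M.~Gromov's essay \cite{Gro00}; the wording is ours.

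\begin{questions}
Fix the dimension $n$.
\begin{enumerate}[label={\rm(\Alph*)}]
\item Let $p$ be an odd prime. Is $b_*(\R X;\F_p)$ bounded by a function of the Betti numbers of\, $\C X$ modulo $2$?
\item Is the simplicial volume $\|\R X\|$ bounded by a function of the characteristic numbers of\, $\C X$?
\end{enumerate}
\end{questions}

Both answers are positive for $n\leq 2$; see Proposition~\ref{prop:surfaces}. We prove that both are negative for every $n\geq3$.

\subsubsection*{Odd torsion}
One could hope to repair Question~(A) by taking the whole integral cohomology of $\C X$ into account. Our main result excludes this from dimension $4$ on. Below, $E$ is an elliptic curve.

\begin{introfour}[Torsion-free complex loci]
Let $p$ be an odd prime, $n\geq4$, and $k\geq 1$. There is a real variety $X$ of dimension $n$ such that
\begin{enumerate}
\item $\C X$ has the integral cohomology groups and the Hodge numbers of $E\times(\PP^1)^{n-1}$,
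\item all the Chern numbers of\, $\C X$ vanish,
\item $b_*(\R X;\F_p)\geq 4k$.
\end{enumerate}
\end{introfour}

We deduce rational examples in dimension at least $10$; see Corollary~\ref{cor:rational}. For threefolds, we can prescribe the torsion of the real locus, at the cost of odd torsion in the complex locus.

\begin{introthree}[Prescribed torsion]
Let $A$ be a non-trivial finite Abelian group of odd order. There is a real threefold $X$ such that
\begin{enumerate}
\item $\C X$ has the Hodge numbers of $E\times(\PP^1)^2$, and also its Betti numbers over every field in which $|A|$ is invertible, in particular over $\F_2$,
\item all the Chern numbers of\, $\C X$ vanish,
\item $\R X$ is connected, and $H_1(\R X;\Z)\cong\Z\oplus A$.
\end{enumerate}
\end{introthree}

The varieties of both theorems are flat bundles over $E$. In the first one, the monodromy contains an element of order $2$ and an element of order $p$. Over any field, one of them removes almost all the homology of the fibre from the homology of $\C X$. The real locus, however, lies over a circle along which the monodromy has order $p$. Such a monodromy is unipotent modulo $p$, so a fixed proportion of the homology of the real fibre survives.

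The complex side of this mechanism is not new. Coprime exponents make homology disappear in E.~Brieskorn's examples \cite{Bri66}, and finite monodromy over Abelian varieties produces the rational cohomology tori of O.~Debarre, Z.~Jiang, and M.~Lahoz \cite{DJL17}. Hiding vanishing cycles in a local system without cohomology is also an idea from the study of the homology fibre bundles of J.~Fern\'andez de Bobadilla and J.~Koll\'ar \cite{FK12}. Our contribution is a real structure for which the cancellation fails on the real locus.

\subsubsection*{Simplicial volume}
All the characteristic numbers of $\C X$ are determined by its Chern numbers. Our first answer to Question~(B) fixes these together with the cohomology groups.

\begin{introrat}[Rational threefolds]
There are a complex rational surface $S$ and real threefolds $(Y_k)_{k\geq1}$, rational over $\R$, such that every $\C Y_k$ has the integral cohomology groups, the Hodge numbers, and the Chern numbers of\, $\PP^1\times S$, and
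\begin{equation*}
\|\R Y_k\|=k\,\|\R Y_1\|>0.
\end{equation*}
\end{introrat}

The proof uses blow-ups along real links, a source of complicated real loci that goes back to R.~Benedetti and A.~Marin \cite{BM92}. These real loci are non-orientable. J.~Koll\'ar \cite{Kol99} showed that the minimal model program changes orientable real loci of threefolds very little, so one might expect a bound in the orientable case. There is none.

\begin{introhyp}[Hyperbolic real loci]
Let $(n_1,n_2,n_3)\in4\Z\times24\Z\times4\Z$. There are real threefolds of general type with $(c_1^3,c_1c_2,c_3)=(n_1,n_2,n_3)$ whose real loci are connected, orientable, hyperbolic manifolds of arbitrarily large volume.
\end{introhyp}

The difficulty here is to control $c_1c_2=24\chi(\OO)$, which is a birational invariant. We adapt the threefolds of general type with $\chi(\OO)=0$ found by L.~Ein and R.~Lazarsfeld \cite{EL97}. Products and a separate construction in dimension $4$ then give the remaining cases.

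\begin{introall}
For every $n\geq3$, there are real varieties of dimension $n$ whose Chern numbers all vanish and whose real loci are connected and have arbitrarily large simplicial volume.
\end{introall}

We leave three refinements open. We do not know whether the integral cohomology of $\C X$ bounds $b_*(\R X;\F_p)$ when $n=3$, nor whether it bounds $\|\R X\|$ when $n=4$. We also do not decide whether the diffeomorphism type of $\C X$ bounds either quantity.

\section{Conventions and classical results}

\begin{ntn}
A \emph{real variety} is always smooth, projective, and geometrically connected. Equivalently, it is a connected complex projective manifold with an antiholomorphic involution $\sigma$. We put
\begin{equation*}
\omega\coloneqq1+i,\qquad\Lambda\coloneqq\Z\omega\oplus\Z\bar\omega,\qquad E\coloneqq\C/\Lambda.
\end{equation*}
Complex conjugation makes $E$ a real curve. Its real locus is the single circle $\R/2\Z$, and $2=\omega+\bar\omega$. If $C$ is a complex curve, $\bar C$ is the same surface with the opposite complex structure. The exchange of the factors makes $C\times\bar C$ a real surface with real locus $C$.
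\end{ntn}

We use two facts about finite group actions; see \cite[Chapter~III]{Bre72}. All our actions can be triangulated.

\begin{thm}\label{thm:smith}
Let $G$ be a finite group acting simplicially on a complex $K$.
\begin{enumerate}
\item\label{it:transfer} If\, $|G|$ is invertible in the field $\F$, then $H_*(K/G;\F)\cong H_*(K;\F)^G$.
\item\label{it:floyd} If $K$ is finite and $|G|$ is a prime $\ell$, then $b_*(K^G;\F_\ell)\leq b_*(K;\F_\ell)$.
\end{enumerate}
\end{thm}

\begin{dfn}
The \emph{simplicial volume} $\|M\|$ of a closed oriented manifold $M$ is the infimum of the $\ell^1$-norms of the real singular cycles that represent its fundamental class. For a connected non-orientable manifold, it is half that of the orientation cover. It is additive over connected components.
\end{dfn}

\begin{thm}[\textit{cf.} \cite{Gro82,Som81}]\label{thm:volume}
Let $M$ and $N$ be closed manifolds, and let $v_3$ be the volume of the regular ideal hyperbolic tetrahedron.
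\begin{enumerate}
\item\label{it:cover} A $k$-sheeted cover of $M$ has simplicial volume $k\|M\|$.
\item\label{it:product} We have $\|M\times N\|\geq\|M\|\,\|N\|$.
\item If $M$ is a connected surface, then $\|M\|=\max(0,-2\chi(M))$. If $M$ is a hyperbolic $3$-manifold, then $\|M\|=\vol(M)/v_3$.
\item\label{it:tori} Suppose that $M$ is an orientable $3$-manifold, cut along disjoint $\pi_1$-injective tori. If the interior of one of the pieces is hyperbolic of finite volume $v$, then $\|M\|\geq v/v_3$.
\end{enumerate}
\end{thm}

\section{Flat bundles over a real elliptic curve}

\begin{dfn}\label{dfn:flat}
For a space $S$ with an action of $\Lambda$, we set
\begin{equation*}
S_\Lambda\coloneqq(\C\times S)/\Lambda,
\end{equation*}
where $\lambda$ sends $(\xi,y)$ to $(\xi+\lambda,\lambda y)$. It is a fibre bundle over $E$ with fibre $S$.

Let $F$ be a real variety. We say that a holomorphic automorphism $\alpha$ of $\C F$ is \emph{admissible} if it has finite order and commutes with $\bar\alpha\coloneqq\sigma\alpha\sigma$. In this case, we let $\omega$ act by $\alpha$ and $\bar\omega$ act by $\bar\alpha$. The map $(\xi,y)\mapsto(\bar\xi,\sigma y)$ conjugates the action of $\lambda\in\Lambda$ to that of $\bar\lambda$. Hence it descends to an antiholomorphic involution of $(\C F)_\Lambda$. We denote the resulting pair by $X(F,\alpha)$.
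\end{dfn}

\begin{prop}\label{prop:flat}
Let $\alpha$ be an admissible automorphism of order $m$, and let $X=X(F,\alpha)$.
\begin{enumerate}
\item\label{it:chern} $X$ is a real variety, and all its Chern numbers vanish.
\item\label{it:inv} If $m$ is invertible in $\F$, then $H^*(\C X;\F)\cong H^*(E;\F)\otimes H^*(\C F;\F)^\Lambda$. For $\F=\C$, this isomorphism respects the Hodge decompositions.
\item\label{it:real} $\R X$ is the mapping torus of the restriction of $\alpha\bar\alpha$ to $\R F$.
\end{enumerate}
\end{prop}

\begin{proof}
The manifold $\C X$ is the quotient of $(\C/m\Lambda)\times\C F$ by a free holomorphic action of $\Lambda/m\Lambda$. Thus it is projective. Its Chern numbers are proportional to those of this product, which vanish because the first factor has trivial tangent bundle. Translations act trivially on the cohomology of $\C/m\Lambda\cong E$, so Theorem~\ref{thm:smith}\eqref{it:transfer} gives the second assertion.

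A real point of $X$ lies over $\R E$, so it has a representative $(\xi,y)$ with $\xi\in\R$. Since $\Lambda$ acts freely on $\C$, the class of such a pair is real if and only if $\sigma y=y$. Therefore, $\R X$ is the quotient of $\R\times\R F$ by $\Lambda\cap\R=\Z(\omega+\bar\omega)$.
\end{proof}

The next two lemmas are used for the complex locus and the real locus, respectively.

\begin{lem}[Cancellation]\label{lem:cancel}
Let $S$ be a complex algebraic variety on which $\Lambda$ acts algebraically through a finite group, and let $\F$ be a field. Suppose that some $\lambda\in\Lambda$ acts with order invertible in $\F$ and that $S/\langle\lambda\rangle$ is contractible. Then $H_*(S_\Lambda;\F)\cong H_*(E;\F)$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:smith}\eqref{it:transfer}, the element $\lambda$ fixes no non-zero vector of the reduced homology $\widetilde H_q(S;\F)$. Hence $\lambda-1$ is an automorphism of this $\Lambda$-module, and it induces an automorphism of $H_*(\Lambda;\widetilde H_q(S;\F))$. On the other hand, an Abelian group acts trivially on its own homology with any coefficients. So this automorphism is zero, and $H_*(\Lambda;\widetilde H_q(S;\F))$ vanishes for all $q$. The Leray--Serre spectral sequence of $S_\Lambda\to E$ gives the result.
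\end{proof}

\begin{lem}[Persistence]\label{lem:persist}
Let $g$ be a diffeomorphism of prime order $p$ of a closed manifold $M$, and let $M_g$ be its mapping torus. Then
\begin{equation*}
b_*(M_g;\F_p)\geq\frac2p\,b_*(M^g;\F_p).
\end{equation*}
\end{lem}

\begin{proof}
Let $N$ be the endomorphism $g_*-1$ of $H_*(M;\F_p)$. The Wang sequence gives $b_*(M_g;\F_p)=2\dim\ker N$. Since $N^p=g_*^p-1=0$, we have $p\dim\ker N\geq b_*(M;\F_p)$. We conclude by Theorem~\ref{thm:smith}\eqref{it:floyd}.
\end{proof}

\section{Odd torsion in real loci}

\subsubsection*{Construction of the fibre}
Let $p$ be an odd prime, $\zeta$ be a primitive $p$-th root of unity, and $k\geq1$. Let $P\in\R[s]$ be monic of degree $2pk$, with $2pk$ distinct real roots. We consider the smooth affine threefold
\begin{equation*}
V\coloneqq\left\{(u,v,z,s)\in\C^4\mid u^p+v^p+z^2=P(s)\right\}
\end{equation*}
with the maps
\begin{equation}\label{eq:maps}
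\sigma(u,v,z,s)\coloneqq(\bar v,\bar u,\bar z,\bar s),\qquad\alpha(u,v,z,s)\coloneqq(\zeta u,v,-z,s).
\end{equation}
Then $\bar\alpha(u,v,z,s)=(u,\zeta^{-1}v,-z,s)$, which commutes with $\alpha$.

To compactify $V$, let $T\to\PP^1$ be the $\PP^2$-bundle obtained by adding a divisor at infinity $H$ to the total space of $\OO(2k)\oplus\OO(2k)$. The complement $T\setminus H$ is covered by two charts, with coordinates
\begin{equation*}
(u,v,s)\quad\text{and}\quad(u',v',s')=(us^{-2k},vs^{-2k},s^{-1}).
\end{equation*}
The divisor $H$ is $\PP^1\times\PP^1$, with coordinates $([u:v],s)$. Let $B\subset T$ be the closure of the surface $u^p+v^p=P(s)$. In homogeneous fibre coordinates, its equations over the two charts of $\PP^1$ are
\begin{equation*}
u^p+v^p=P(s)w^p\quad\text{and}\quad u'^p+v'^p=s'^{\,2pk}P(1/s')\,w^p.
\end{equation*}
So $B$ is smooth, and it meets $H=\{w=0\}$ transversally along the $p$ disjoint sections $u^p+v^p=0$.

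Let $\widetilde T$ be the blow-up of $T$ along $B\cap H$, with exceptional divisor $D$. The strict transforms $\widetilde B$ and $\widetilde H$ are smooth and disjoint. If $\widetilde T_\infty$ denotes the fibre over $s=\infty$, the rational function $P(s)-u^p-v^p$ has divisor
\begin{equation}\label{eq:divisor}
\widetilde B-p\widetilde H-(p-1)D-2pk\,\widetilde T_\infty\equiv\widetilde B+\widetilde H\pmod 2.
\end{equation}

\begin{dfn}\label{dfn:F}
We denote by $F$ the normalisation of $\widetilde T$ in the function field of $V$.
\end{dfn}

By \eqref{eq:divisor}, $F$ is the double cover of $\widetilde T$ branched along $\widetilde B\sqcup\widetilde H$. Hence it is a smooth projective threefold containing $V$. The maps \eqref{eq:maps} act on $T$ and preserve $B$ and $H$. Therefore they lift to $\widetilde T$ and extend from $V$ to $F$. In this way, $F$ is a real variety and $\alpha$ is an admissible automorphism.

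\begin{prop}\label{prop:complex}
The complex locus of $X=X(F,\alpha)$ has the integral cohomology groups and the Hodge numbers of $E\times(\PP^1)^3$.
\end{prop}

\begin{proof}
Let $\F$ be any field. We first show that $b_*(\C X;\F)\leq32$. We cut $\C F$ into eight smooth $\Lambda$-invariant strata $S$ and check that $b_*(S_\Lambda;\F)=4$ for each of them.
\begin{enumerate}
\item Over $T\setminus H$, we take the two strata $V$ and
\begin{equation*}
V_\infty\coloneqq\{u'^p+v'^p+z'^2=1\},
\end{equation*}
the latter lying over $s=\infty$, with $z'=zs^{-pk}$. The element $\alpha^p$ has order $2$ and only changes the sign of $z$. The element $\alpha^2$ has order $p$ and only multiplies $u$ by $\zeta^2$. The quotients of $V$ and $V_\infty$ by either element are affine spaces, since their equations can be solved for $z^2$ or for $u^p$. One of the orders $2$ and $p$ is invertible in $\F$, so Lemma~\ref{lem:cancel} applies.
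\item Over $D\setminus\widetilde H$, we take the two strata $s\neq\infty$ and $s=\infty$. Each of the $p$ components of $D$ is a $\PP^1$-bundle over $\PP^1$, on which $\widetilde B$ and $\widetilde H$ cut out two disjoint sections. Removing the second one leaves a line bundle, and the double cover is branched exactly along its zero section. The radial retraction onto this section lifts to the cover. Thus each of the two strata has $p$ contractible components, and $\alpha$ permutes them transitively. It follows that $S_\Lambda$ has the homotopy type of a $2$-torus.
\item The part over $\widetilde H$ is isomorphic to $\PP^1\times\PP^1$. The group $\Lambda$ acts diagonally on $[u:v]$ and trivially on $s$, so it preserves the four standard affine cells. We take them as strata. Again, $S_\Lambda$ has the homotopy type of a $2$-torus.
\end{enumerate}
The strata can be ordered so that each is open in the union of itself and the following ones. Each $S_\Lambda$ is a complex manifold, so by Poincar\'e duality its cohomology with compact supports has total dimension $4$. The long exact sequences of cohomology with compact supports give $b_*(\C X;\F)\leq8\cdot4=32$.

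For the opposite inequality, consider the double cover $\C X\to\widetilde T_\Lambda$. It induces an injection in rational cohomology. The manifold $T_\Lambda$ is the projectivisation of a sum of three line bundles over $E\times\PP^1$. The manifold $\widetilde T_\Lambda$ is its blow-up along $(B\cap H)_\Lambda\cong E'\times\PP^1$, where $E'$ is a connected unramified cover of $E$ of degree $p$. The Hodge polynomial of $\widetilde T_\Lambda$ is therefore
\begin{equation*}
(1+x)(1+y)(1+xy)\left((1+xy+x^2y^2)+xy\right)=(1+x)(1+y)(1+xy)^3.
\end{equation*}
This is the Hodge polynomial of $E\times(\PP^1)^3$, and its value at $(1,1)$ is $32$. Hence
\begin{equation*}
32\leq b_*(\C X;\Q)\leq b_*(\C X;\F)\leq32
\end{equation*}
for every field $\F$. So $\C X$ and $\widetilde T_\Lambda$ have the same Hodge numbers, and $H^*(\C X;\Z)$ has no torsion by the universal coefficient theorem.
\end{proof}

\begin{prop}\label{prop:real}
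The real locus of $X=X(F,\alpha)$ satisfies $b_*(\R X;\F_p)\geq4k$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:flat}\eqref{it:real}, $\R X$ is the mapping torus of the restriction to $\R F$ of
\begin{equation*}
g=\alpha\bar\alpha\colon(u,v,z,s)\longmapsto(\zeta u,\zeta^{-1}v,z,s),
\end{equation*}
which has order $p$. Over $T\setminus H$, the fixed locus of $g$ is given by $u=v=0$. It is the smooth projective hyperelliptic curve $z^2=P(s)$. As the $2pk$ roots of $P$ are real, the real locus of this curve consists of $pk$ circles. These circles form a subset of $(\R F)^g$ that is open and compact. Thus $b_*((\R F)^g;\F_p)\geq2pk$, and Lemma~\ref{lem:persist} gives the result.
\end{proof}

\begin{thm}[Torsion-free complex loci]\label{thm:fourfolds}
Let $p$ be an odd prime, $n\geq4$, and $k\geq 1$. There is a real variety $X$ of dimension $n$ such that
\begin{enumerate}
\item $\C X$ has the integral cohomology groups and the Hodge numbers of $E\times(\PP^1)^{n-1}$,
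\item all the Chern numbers of\, $\C X$ vanish,
\item $b_*(\R X;\F_p)\geq 4k$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $X(F,\alpha)\times(\PP^1)^{n-4}$, and apply Propositions~\ref{prop:flat}\eqref{it:chern}, \ref{prop:complex}, and~\ref{prop:real} together with the K\"unneth formula.
\end{proof}

The fundamental group of $\C X$ is used in this construction, but the phenomenon does not depend on it.

\begin{cor}\label{cor:rational}
Let $p$ be an odd prime and $n\geq10$. There are real varieties $(Z_k)_{k\geq1}$ of dimension $n$, rational over $\R$, such that the groups $H^*(\C Z_k;\Z)$ are torsion-free and independent of $k$, and $b_*(\R Z_k;\F_p)\geq4k$.
\end{cor}

\begin{proof}
Up to taking products with $\PP^1$, we may assume that $n=10$. Let $X$ be the fourfold of Theorem~\ref{thm:fourfolds} and $M=\R X$. Embed $X$ by the square of a very ample real line bundle, and project it isomorphically into $\PP^{10}$ from a general real centre. Let $Z_k$ be the blow-up of $\PP^{10}$ along $X$. The blow-up formula gives the statement on $\C Z_k$.

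The real exceptional divisor $M'$ is an $\R\PP^5$-bundle over $M$. The class $w_1(\R\PP^{10})$ vanishes on $M$ by the choice of the embedding, so the orientation character of the fibres is $w_1(M)$. Since $\dim M=4$, the Leray--Serre spectral sequence and Poincar\'e duality give $H_{5+j}(M';\F_p)\cong H^{4-j}(M;\F_p)$ for $j\geq0$. In the exact sequence
\begin{equation*}
H_{q+1}(\R\PP^{10};\F_p)\longrightarrow H_q(M';\F_p)\longrightarrow H_q(M;\F_p)\oplus H_q(\R Z_k;\F_p),
\end{equation*}
the first group and $H_q(M;\F_p)$ vanish for $q\geq5$. Hence $b_*(\R Z_k;\F_p)\geq b_*(M;\F_p)$.
\end{proof}

\subsubsection*{Threefolds}
If only the prime $2$ has to be controlled on the complex side, the element of order $2$ is not needed, and the fibre can be a surface.

\begin{thm}[Prescribed torsion]\label{thm:threefolds}
Let $A$ be a non-trivial finite Abelian group of odd order. There is a real threefold $X$ such that
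\begin{enumerate}
\item $\C X$ has the Hodge numbers of $E\times(\PP^1)^2$, and also its Betti numbers over every field in which $|A|$ is invertible, in particular over $\F_2$,
\item all the Chern numbers of\, $\C X$ vanish,
\item $\R X$ is connected, and $H_1(\R X;\Z)\cong\Z\oplus A$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $A=\bigoplus_{j=1}^r\Z/d_j$ with $d_j\geq3$, and let $m=|A|^2$. Set $d_0=d_{r+1}=m$ and
\begin{equation*}
a_0=1,\qquad a_j=m/d_j\quad(1\leq j\leq r),\qquad a_{r+1}=-(a_0+\cdots+a_r).
\end{equation*}
Since $a_{r+1}\equiv-1$ modulo $|A|$, each $a_j$ has order $d_j$ in $\Z/m$. We have $\sum_{j=0}^{r+1}(1-1/d_j)>2$, so there is a cocompact Fuchsian group
\begin{equation*}
\Delta=\left\langle\gamma_0,\ldots,\gamma_{r+1}\mid\gamma_j^{d_j}=1,\ \gamma_0\cdots\gamma_{r+1}=1\right\rangle
\end{equation*}
with $\HH^2/\Delta\cong\PP^1$. The morphism $\varphi\colon\Delta\to\Z/m$ that sends $\gamma_j$ to $a_j$ is onto and has torsion-free kernel. Let $C=\HH^2/\ker\varphi$, and let $\rho$ be the automorphism of $C$ induced by $\gamma_0$. It has order $m$, and $C/\langle\rho\rangle\cong\PP^1$.

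The automorphism $\alpha=(\rho,\mathrm{id})$ of $C\times\bar C$ is admissible, with $\bar\alpha=(\mathrm{id},\rho)$. Let $X=X(C\times\bar C,\alpha)$. The quotient of $C\times\bar C$ by $\Lambda$ is $\PP^1\times\PP^1$, so Proposition~\ref{prop:flat} gives the first two assertions. It also shows that $\R X$ is the mapping torus of $\rho$. This manifold is the quotient of $\R\times\HH^2$ by the free action of
\begin{equation*}
\Gamma=\{(t,\gamma)\in\Z\times\Delta\mid t\equiv\varphi(\gamma)\bmod m\}.
\end{equation*}
The group $\Gamma$ is a central extension of $\Delta$ by the infinite cyclic group generated by $h=(m,1)$. With the lifts $x_j=(a_j,\gamma_j)$, its abelianisation has generators $h,x_0,\ldots,x_{r+1}$ and relations
\begin{equation*}
d_jx_j=\frac{d_ja_j}{m}\,h,\qquad x_0+\cdots+x_{r+1}=0.
\end{equation*}
The relation of index $0$ reads $h=mx_0$. In terms of $y_j=x_j-a_jx_0$, the others become $d_jy_j=0$ and $y_1+\cdots+y_{r+1}=0$. We eliminate $y_{r+1}$. The relation $my_{r+1}=0$ is then redundant, and we obtain $\Z x_0\oplus A$.
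\end{proof}

\section{Chern numbers of blow-ups}

Let $X$ be a complex projective threefold. Blow-ups do not change $c_1c_2=24\chi(\OO_X)$. Blowing up a point changes $(c_1^3,c_3)$ by $(-8,2)$. Blowing up a smooth connected curve $C$ of genus $g$ changes it by
\begin{equation}\label{eq:blowup}
\left(-2c_1(X)\cdot C-(2-2g),\ 2-2g\right);
\end{equation}
\textit{cf.} \cite[Section~4.6]{GH78}.

\begin{lem}[Adjustment of Chern numbers]\label{lem:adjust}
Let $X$ be a real threefold and $(e,e')\in4\Z\times4\Z$. There is a sequence of blow-ups along smooth real centres without real points that changes $(c_1^3,c_3)$ by $(e,e')$. In particular, it does not change $\R X$.
\end{lem}

\begin{proof}
Let $\Sigma\subset\Z^2$ be the set of the changes of $\left(\frac12(c_1^3+c_3),\frac12c_3\right)$ that can be produced, over any given point of any complex threefold, by blowing up smooth centres. This set is closed under addition. It suffices to prove that $\Sigma=\Z^2$. Indeed, we can then make a modification over a non-real point of $X$ and the conjugate modification over the conjugate point.

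Blow up the given point, and let $\Pi$ be the exceptional plane. Then blow up, one after another, smooth curves $C_1,\ldots,C_r$ of degrees $e_1,\ldots,e_r$ in the successive strict transforms of $\Pi$, which are all isomorphic to $\PP^2$. Before the $j$-th step, the normal bundle of this plane has degree $-1-\sum_{i<j}e_i$. So $c_1\cdot C_j=e_j(2-\sum_{i<j}e_i)$, and by \eqref{eq:blowup} the set $\Sigma$ contains
\begin{equation*}
\Big(-3-\sum_je_j\big(2-\sum_{i<j}e_i\big),\ 1+\sum_j\big(1-g(C_j)\big)\Big).
\end{equation*}
Taking no curve, one line, ten lines, and one curve of degree $10$, we find
\begin{equation*}
w_0=(-3,1),\quad w_1=(-5,2),\quad w_2=(22,11),\quad w_3=(-23,-34).
\end{equation*}
We have $99w_0+25w_2+11w_3=0$. Hence $\Sigma$ contains the subgroup generated by $w_0$ and $w_2$, which has finite index. A submonoid of $\Z^2$ with this property is a subgroup. As $(w_0,w_1)$ is a basis of $\Z^2$, we get $\Sigma=\Z^2$.
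\end{proof}

\begin{lem}\label{lem:trivial}
Let $Z$ be a smooth surface with trivial normal bundle in a projective fourfold. Blowing up $Z$ changes each Chern number by a universal linear combination of $c_1^2(Z)$ and $c_2(Z)$.
\end{lem}

\begin{proof}
By Porteous' formula \cite[Theorem~15.4]{Ful98}, the Chern classes of the blow-up differ from the pulled-back ones by push-forwards from the exceptional divisor. The classes pushed forward are universal polynomials in the tautological class and in the Chern classes of $Z$ and of its normal bundle. The restrictions of all these classes to the exceptional divisor have the same form. By the projection formula, the change of a Chern number is the integral of such a polynomial over the exceptional divisor, which here is $Z\times\PP^1$.
\end{proof}

\section{Threefolds of large simplicial volume}

\subsubsection*{Rational threefolds}
We build a smooth family of rational surfaces over $\PP^1$ whose Chern numbers are unaffected by base change.

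\begin{thm}[Rational threefolds]\label{thm:rational}
There are a complex rational surface $S$ and real threefolds $(Y_k)_{k\geq1}$, rational over $\R$, such that every $\C Y_k$ has the integral cohomology groups, the Hodge numbers, and the Chern numbers of\, $\PP^1\times S$, and
\begin{equation*}
\|\R Y_k\|=k\,\|\R Y_1\|>0.
\end{equation*}
\end{thm}

\begin{proof}
Choose a coordinate $t$ on $\PP^1$ in which $\R\PP^1$ is the unit circle. Let $\beta$ be a pseudo-Anosov pure braid on three strands, for instance $(s_1s_2^{-1})^3$ in the standard generators; \textit{cf.} \cite{FM12}. We represent it by three non-constant maps $\R\PP^1\to\R^2$ with disjoint graphs. By approximation, we may take them to be trigonometric polynomials. They then extend to real morphisms $\varphi_1,\varphi_2,\varphi_3\colon\PP^1\to\PP^2$. Their degrees $e_1,e_2,e_3$ are even, since the preimage of the line at infinity has no real point.

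The nearby real triples are Zariski dense among the triples of morphisms of these degrees. After a small perturbation, we may therefore assume that the three complex graphs are disjoint, that the three image curves are distinct, and that $\varphi_1$ is birational onto its image.

Let $\nu=3(e_1+e_2+e_3)$, and let $x_1,\ldots,x_\nu$ consist of $\nu/2$ general non-real points of $\varphi_1(\PP^1)$ and their conjugates. We obtain $Y_1$ from $\PP^1\times\PP^2$ by blowing up the three graphs and then the strict transforms of the curves $\PP^1\times\{x_i\}$. Every centre is a section of a smooth morphism to $\PP^1$, so $Y_1\to\PP^1$ is smooth. The normal bundle of the graph of $\varphi_j$ has degree $3e_j$. The curve $\PP^1\times\{x_i\}$ meets the union of the graphs in one reduced point, so the normal bundle of its strict transform has degree $-1$. Thus the normal degrees of the $r=\nu+3$ centres add up to $0$.

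Let $Y_k$ be the base change of $Y_1$ by the real morphism $t\mapsto t^k$. Blow-ups commute with flat base change. Hence $Y_k$ is obtained from $\PP^1\times\PP^2$ by blowing up $r$ sections, whose normal degrees again add up to $0$. By \eqref{eq:blowup}, a rational curve of normal degree $\delta$ changes $c_1^3$ by $-2\delta-6$. So
\begin{equation*}
(c_1^3,c_1c_2,c_3)(Y_k)=(54-6r,\ 24,\ 6+2r).
\end{equation*}
Moreover, the cohomology of $\C Y_k$ is torsion-free and spanned by algebraic classes, with $b_2=b_4=r+2$. These are the invariants of $\PP^1\times S$, where $S$ is the blow-up of $\PP^2$ at $r$ points.

The map $\R Y_k\to\R Y_1$ is a $k$-sheeted cover, so it remains to show that $\|\R Y_1\|>0$. The last $\nu$ centres have no real point. Therefore $\R Y_1$ is the blow-up of $\R\PP^1\times\R\PP^2$ along the closed braid $\beta$. Choose a disc of $\R^2$ that contains the strands in its interior, and let $W$ be the exterior of the closed braid in the corresponding solid torus. It is the mapping torus of $\beta$ acting on a disc with three holes. By W.~Thurston's theorem \cite{Thu82,Ota96}, its interior is hyperbolic of finite volume.

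The rest of $\R Y_1$ consists of four bundles over the circle whose fibre is a M\"obius band. They are attached along the four boundary tori of $W$. The boundary of a M\"obius band is $\pi_1$-injective, so these tori are $\pi_1$-injective on both sides, and hence in $\R Y_1$. Being orientable, $W$ lifts to the orientation cover, and Theorem~\ref{thm:volume}\eqref{it:tori} applies.
\end{proof}

\subsubsection*{Orientable real loci}
We start with the topological input. We view $\R\PP^1\times\R^2$ as an open subset of $(\R\PP^1)^3$.

\begin{lem}\label{lem:domain}
There are compact connected $3$-dimensional submanifolds $\Omega\subset\R\PP^1\times\R^2$ such that $\pi_1(\Omega)\to\pi_1(\R\PP^1)$ is onto and the double of\, $\Omega$ is hyperbolic of arbitrarily large volume.
\end{lem}

\begin{proof}
Take a handlebody of genus $k\geq2$ in $\R\PP^1\times\R^2$ that contains $\R\PP^1\times\{0\}$. By R.~Myers' theorem \cite[Theorem~1.1]{Mye93}, it contains a properly embedded arc whose exterior $\Omega$ is irreducible, boundary-irreducible, atoroidal, and anannular. Loops can be pushed off the arc, so $\pi_1(\Omega)\to\pi_1(\R\PP^1)$ is onto. The boundary of $\Omega$ is connected of genus $k+1$. By the hyperbolisation theorem \cite{Thu82}, $\Omega$ has a hyperbolic metric with totally geodesic boundary, and so its double is hyperbolic. Y.~Miyamoto \cite{Miy94} proved that the volume of such a manifold $\Omega$ is at least a universal positive multiple of the area of its boundary. Here this area is $4\pi k$.
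\end{proof}

\begin{thm}[Hyperbolic real loci]\label{thm:hyperbolic}
Let $(n_1,n_2,n_3)\in4\Z\times24\Z\times4\Z$. There are real threefolds of general type with $(c_1^3,c_1c_2,c_3)=(n_1,n_2,n_3)$ whose real loci are connected, orientable, hyperbolic manifolds of arbitrarily large volume.
\end{thm}

\begin{proof}
Let $Q=(\PP^1)^3$, and let $\Omega\subset\R Q$ be as in Lemma~\ref{lem:domain}. Approximate a defining function of $\Omega$ in the $C^1$-topology by a trigonometric polynomial. For every large $d$, this gives a real section $\Phi$ of $\OO(2d,2d,2d)$ such that $\{\Phi\geq0\}$ is obtained from $\Omega$ by a small isotopy. We may assume that its complex zero locus is smooth, and we identify $\{\Phi\geq0\}$ with $\Omega$. We take $d\geq4$ even and set
\begin{equation}\label{eq:degrees}
\delta=d-1,\qquad a=\delta^2+2,\qquad b=\delta^4+2\delta^3+3\delta^2+\frac{n_2}{24}.
\end{equation}
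Then $a$ is odd, and $b$ is positive if $d$ is large enough.

Let $f_1$ and $f_2$ be positive definite binary forms of degrees $2a$ and $2b$ on the first and second factors of $Q$. We choose them general, so that the divisors of $\Phi$, $f_1$, and $f_2$ are smooth and cross normally. The equations
\begin{equation*}
z^2=\Phi,\qquad z_1^2=f_1,\qquad z_2^2=f_2
\end{equation*}
define a real threefold $Z$ in the total space of $\OO(d,d,d)\oplus\OO(a,0,0)\oplus\OO(0,b,0)$. The projection $\pi\colon Z\to Q$ is finite of degree $8$. The involution $\iota$ that changes the signs of $z$, $z_1$, and $z_2$ has $N=8abd$ fixed points, all isolated. Let $\varepsilon\colon\widetilde Z\to Z$ be their blow-up, with exceptional divisor $R$. Then $X_0=\widetilde Z/\iota$ is a smooth real threefold, and $q\colon\widetilde Z\to X_0$ is a double cover ramified along $R$.

\emph{The real locus.} A real point of $X_0$ comes from a point $y\in\widetilde Z$ with $\sigma y\in\{y,\iota y\}$. Its image in $Q$ is real. There $f_1$ is positive, so $z_1$ is real and non-zero. This excludes both $\sigma y=\iota y$ and $y\in R$. Hence $\R X_0=\R Z/\iota$.

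The set $\R Z$ lies over $\Omega$. The real line bundle $\OO(0,b,0)$ is trivial on $\R\PP^1\times\R^2$, so $\R X_0$ is the part of $\R Z$ where $z_2>0$. Since $d$ is even, the equation $z^2=\Phi$ defines the double of $\Omega$. Since $a$ is odd, the equation $z_1^2=f_1$ defines the connected double cover of $\R\PP^1$. So $\R X_0$ is the pull-back of this cover to the double of $\Omega$. By Lemma~\ref{lem:domain}, it is connected, orientable, and hyperbolic, and its volume is as large as we want.

\emph{The number $c_1c_2$.} The cohomology of $\OO_{X_0}$ is the $\iota$-invariant part of that of $\OO_Z$. The invariant part of $\pi_*\OO_Z$ corresponds to the monomials $1$, $z_1z_2$, $zz_1$, and $zz_2$. It is
\begin{equation*}
\OO\oplus\OO(-a,-b,0)\oplus\OO(-d-a,-d,-d)\oplus\OO(-d,-d-b,-d).
\end{equation*}
Using \eqref{eq:degrees}, we get
\begin{equation*}
\chi(\OO_{X_0})=1+(a-1)(b-1)-\delta^2(2\delta+a+b)=b-\delta^4-2\delta^3-3\delta^2=\frac{n_2}{24}.
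\end{equation*}
Thus $c_1c_2(X_0)=n_2$.

\emph{The other Chern numbers.} By adjunction, the Chern classes of $Z$ are pulled back from integral classes of $Q$. So its Chern numbers are divisible by $8$. Moreover, $K_Z=\pi^*\OO(d+a-2,d+b-2,d-2)$ is ample. We have
\begin{equation*}
q^*K_{X_0}=K_{\widetilde Z}-R=\varepsilon^*K_Z+R.
\end{equation*}
This class is big, so $X_0$ is of general type. Taking its cube, and counting Euler characteristics, we find
\begin{equation*}
c_1^3(X_0)=\tfrac12\left(c_1^3(Z)-N\right),\qquad c_3(X_0)=\tfrac12\left(c_3(Z)+5N\right).
\end{equation*}
Both numbers are divisible by $4$. By Lemma~\ref{lem:adjust}, we can change them to $n_1$ and $n_3$ without changing the real locus or the birational class.
\end{proof}

\section{Simplicial volume in the other dimensions}

\begin{thm}\label{thm:all}
For every $n\geq3$, there are real varieties of dimension $n$ whose Chern numbers all vanish and whose real loci are connected and have arbitrarily large simplicial volume.
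\end{thm}

\begin{proof}
Let $C$ be a complex curve of genus $2$, so that $\|C\|=4$. If $n\neq4$, take the product of one or two threefolds of Theorem~\ref{thm:hyperbolic}, with $n_1=n_2=n_3=0$, and of copies of $C\times\bar C$. Its Chern numbers vanish, and we conclude by Theorem~\ref{thm:volume}\eqref{it:product}.

If $n=4$, we start from $C\times\bar C\times\PP^1\times E$, whose Chern numbers vanish. Choose $c\in C$ and $x\in\R\PP^1$. In $E$, choose $2k$ real points $y_i$ and $k$ pairs of conjugate points $\xi_j,\bar\xi_j$, all distinct. We blow up the surfaces
\begin{equation*}
C\times\bar C\times\{x\}\times\{y_i\},\qquad C\times\{c\}\times\PP^1\times\{\xi_j\},\qquad\{c\}\times\bar C\times\PP^1\times\{\bar\xi_j\}.
\end{equation*}
They are disjoint, their normal bundles are trivial, and their union is real. The $2k$ surfaces of the first kind have $(c_1^2,c_2)=(8,4)$, and the other $2k$ have $(c_1^2,c_2)=(-8,-4)$. By Lemma~\ref{lem:trivial}, the Chern numbers remain zero. Only the centres of the first kind have real points. So the real locus is the product of $C$ with a torus blown up at $2k$ points, and its simplicial volume is at least $16k$.
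\end{proof}

\begin{rem}
For $n\geq5$, one can also multiply the threefolds $Y_k$ of Theorem~\ref{thm:rational} by copies of $Y_1$ and of the blow-up of $\PP^2$ at two real points. This gives rational varieties with fixed cohomology groups, Hodge numbers, and Chern numbers, and with real loci of unbounded simplicial volume.
\end{rem}

We finish by checking that the dimension $3$ cannot be lowered in either question.

\begin{prop}\label{prop:surfaces}
Let $X$ be a real variety of dimension at most $2$. Then $b_*(\R X;\F_p)\leq b_*(\C X;\F_2)$ for every prime $p$, and $\|\R X\|$ is bounded by a function of the Chern numbers of\, $\C X$.
\end{prop}

\begin{proof}
The homology of a closed manifold of dimension at most $2$ has no odd torsion, so the first assertion follows from \eqref{eq:ST}. Circles have zero simplicial volume. We may therefore assume that $X$ is a surface. By \eqref{eq:ST} and Poincar\'e duality,
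\begin{equation*}
\|\R X\|\leq2b_*(\C X;\F_2)=2c_2(X)+8b_1(\C X;\F_2).
\end{equation*}
We now use the classification of surfaces \cite{BHPV04}. The birational invariant $b_1(\C X;\F_2)$ equals $2-2\chi(\OO_X)$ in Kodaira dimension $-\infty$ and is at most $4$ in Kodaira dimension $0$. In Kodaira dimension $2$, it is bounded in terms of $\chi(\OO_X)$, because the minimal models with given $\chi(\OO_X)$ form finitely many families.

In Kodaira dimension $1$, the elliptic fibration of $X$ is canonical, hence real. Its reduced fibres $X_t$ have Euler characteristics $e_t\geq0$, whose sum is $c_2(X)$. If $e_t=0$, then $X_t$ is smooth, and $\R X_t$ is a union of circles. If $e_t>0$, then Theorem~\ref{thm:smith}\eqref{it:floyd} gives
\begin{equation*}
b_*(\R X_t;\F_2)\leq b_*(\C X_t;\F_2)\leq e_t+4\leq5e_t.
\end{equation*}
For each component $M$ of $\R X$, additivity of the Euler characteristic gives $\chi(M)=\sum_{e_t>0}\chi(M\cap X_t)$. Hence $\sum_M|\chi(M)|\leq5c_2(X)$, and $\|\R X\|\leq10c_2(X)$.
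\end{proof}

\end{document}
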